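\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\mathbf w}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The Beavers--Joseph law on curved interfaces]{Homogenization of the Dirichlet problem at a curved porous interface: the Beavers--Joseph law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 35B27; Secondary 42B20, 76S05}
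\keywords{Homogenization, boundary layer, Stokes system, Beavers--Joseph law, lattice points}

\begin{abstract}
Let $(u_\e,p_\e)$ solve the Stokes system outside those grains of an $\e$-periodic array whose centers lie in a smooth body $D\subset\R^d$ $(d\ge2)$. The array is not fitted to $\partial D$ in any way.

We prove that the Beavers--Joseph--Saffman slip law and the pressure jump law hold on $\partial D$, with coefficients that depend only on the grain and on the normal. If $D$ is uniformly convex, then
$$
\e^{-1}\|u_\e-u_0-\e u_1\|_{L^2}+\|p_\e-p_D\|_{L^2(D\setminus\text{grains})}\le C|\ln\e|^C\begin{cases}\e^{1/3},&d=2,\\ \e^{1/2},&d\ge3.\end{cases}
$$
Here $u_0$ is the no-slip flow around $D$, $u_1$ is the slip correction, and $p_D$ is the Darcy pressure. For $d\ge3$ the velocity estimate is sharp up to the logarithm. Both laws also hold, without a rate, on every smooth interface whose normal is irrational almost everywhere.
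\end{abstract}
\maketitle

\section{Introduction and main result}

This paper concerns the Stokes system with a Dirichlet condition on a rapidly oscillating set,
\begin{equation}\label{P}
-\Delta u_\e+\nabla p_\e=f,\quad \dv u_\e=0\ \text{ in }\Omega\setminus T_\e,\qquad u_\e=0\ \text{ on }\partial\Omega\cup T_\e .
\end{equation}
Here $\Omega\subset\R^d$ $(d\ge2)$ is a container, and
$$
T_\e=\bigcup\{\e(z+T):\ z\in\Z^d,\ \e z\in D\}
$$
is the part of a periodic array of solid grains selected by a body $D\Subset\Omega$. Thus $D$ is a porous medium and $\Omega_0=\Omega\setminus\overline D$ contains free fluid. The interface $\Gamma=\partial D$ cuts the lattice at all angles. We ask which conditions hold on $\Gamma$ as $\e\to0$.

\subsection{Assumptions} We work under the following hypotheses.
\begin{itemize}
\item[(i)] (Grains) $T\subset(-\frac12,\frac12)^d$ is the closure of a smooth open set containing $0$, and $\R^d\setminus T$ is connected.
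\item[(ii)] (Smoothness) $\Omega$ and $D$ are bounded smooth domains, $\Omega_0$ is connected, and $f\in C^\infty(\overline\Omega)$.
\item[(iii)] (Convexity) All principal curvatures of $\Gamma$ are positive.
\end{itemize}
Fix $\varphi_0\in C_0^\infty(\Omega_0)$ with integral one. All pressures in the container are normalized by $\int p\varphi_0=0$. Let $n$ be the unit normal of $\Gamma$ pointing out of $D$.

Let $(u_0,p_0)$ solve the Stokes system with force $f$ in $\Omega_0$, with $u_0=0$ on $\partial\Omega_0$. Its shear $\tau=\partial_nu_0$ is tangent to $\Gamma$. Let $(W_j,\pi_j)$ solve the cell problem
$$
-\Delta W_j+\nabla\pi_j=e_j,\quad\dv W_j=0\ \text{ in }\T^d\setminus T,\qquad W_j=0\ \text{ on }T .
$$
Put $W_{ij}=W_j\cdot e_i$, and let $K=\int_{\T^d}W$ be the permeability. In Section \ref{sec-flat} we define, for every unit vector $\nu$, a symmetric map $M(\nu)$ of $\nu^\perp$ and a vector $m(\nu)\in\nu^\perp$. They depend only on $T$ and are H\"older continuous in $\nu$. The effective problems are
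\begin{gather}
-\Delta u_1+\nabla p_1=0,\ \ \dv u_1=0\ \text{ in }\Omega_0,\qquad u_1=M(n)\tau\ \text{ on }\Gamma,\quad u_1=0\ \text{ on }\partial\Omega,\label{slip}\\
\dv K(\nabla p_D-f)=0\ \text{ in }D,\qquad p_D=p_0+m(n)\cdot\tau\ \text{ on }\Gamma.\label{darcy}
\end{gather}
Both are understood in the sense of transposition. We extend $u_0$ and $u_1$ by zero to $D$. The condition on $\Gamma$ in \eqref{slip} is the first order form of the slip law $u=\e M\partial_nu$, proposed by Beavers and Joseph \cite{BJ} and simplified by Saffman \cite{Sa}. The condition in \eqref{darcy} is the pressure jump law. We comment first on earlier work.

\begin{remark}
For a flat interface aligned with the lattice, the slip law was proved by J\"ager and Mikeli\'c \cite{JM}, and the pressure law by Marciniak-Czochra and Mikeli\'c \cite{MM}; see also \cite{ER}. Their boundary layers are periodic along the interface and decay exponentially. Curved interfaces and walls were studied in \cite{Do,NNM}, with a microstructure that is made to follow the surface. Flat quasiperiodic walls were treated in \cite{GM1}. To our knowledge neither law has been proved for a curved interface that cuts a periodic medium.
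\end{remark}

\begin{remark}
Our starting point is the work of Aleksanyan, Shahgholian and Sj\"olin \cite{ASS} on Dirichlet data $g(x,x/\e)$ in uniformly convex domains. For a fixed operator they used curvature and Fourier analysis to obtain $L^p$ rates, and showed that $\e^{1/p}$ cannot be improved. Oscillating operators were treated by G\'erard-Varet and Masmoudi \cite{GM2}. Their $L^2$ exponent was raised in \cite{AKMP,SZ} to any number below $1/2$ for $d\ge3$, and below $1/4$ for $d=2$. Problem \eqref{darcy} is a limit of the same kind, since $p_\e$ oscillates near $\Gamma$ with amplitude of order one.
\end{remark}

\begin{remark}
These works rely on Poisson kernel estimates and on the smoothness of the boundary layer in the periodic variable. We have no such kernel estimates for \eqref{P}. Moreover, grains appear one at a time when the interface moves, so the layer depends discontinuously on the position of $\Gamma$.
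\end{remark}

Our main results are as follows. Put $\delta=\e^{1/3}$ if $d=2$, and $\delta=\e^{1/2}$ if $d\ge3$.

\begin{theorem}\label{T1}(Interface laws) Assume (i)--(iii). There is a constant $C$ such that for all small $\e>0$
$$
\|u_\e-u_0-\e u_1\|_{L^2(\Omega)}\le C\e\delta|\ln\e|^C,\qquad \|p_\e-p_D\|_{L^2(D\setminus T_\e)}\le C\delta|\ln\e|^C .
$$
\end{theorem}

\begin{theorem}\label{T2}(Optimality) Assume (i)--(iii). There is $c>0$, depending only on $T$, such that
$$
\liminf_{\e\to0}\e^{-3/2}\|u_\e-u_0-\e u_1\|_{L^2(\Omega)}\ge c\|\tau\|_{L^2(\Gamma)} .
$$
\end{theorem}

So for $d\ge3$ the exponent $3/2$ is sharp. In the plane, $1/3$ is the classical exponent of the lattice point problem for convex curves, and we do not claim that it is optimal. The laws themselves need no convexity. A condition on irrational normals is enough, as in \cite{KLS} for oscillating data.

\begin{theorem}\label{T3}(General interfaces) Assume (i) and (ii), and suppose that $n(x)\notin\R\Z^d$ for almost every $x\in\Gamma$. Then
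$$
\|u_\e-u_0-\e u_1\|_{L^2(\Omega)}=o(\e),\qquad\|p_\e-p_D\|_{L^2(D\setminus T_\e)}=o(1).
$$
\end{theorem}

The proof rests on one observation. Adding grains shrinks the space of competitors. Hence moving a flat interface by $s$ changes the boundary layer by $O(s)$ in energy, on average over translations of the lattice. This allows us to smooth the layer at any scale $\eta$. The contributions of consecutive scales then differ by a product of two small terms, and we estimate this product by Poisson summation.

Several tools are borrowed. The lifting to $\T^d\times\R$ is due to \cite{GM2}; we use the coordinates of \cite{Mo}. Obtaining regularity by comparing a minimizer with its translates goes back to Nirenberg and Savar\'e \cite{Sv}. Smoothing followed by Poisson summation is the classical method for counting lattice points \cite{H}. The treatment of the pressure by cell averages and skew potentials follows the usual proofs of Darcy's law \cite{Ta,Sh}.

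\subsection{Preliminaries and Notation}
We write $X\lesssim Y$ if $X\le CY$, with $C$ independent of $\e$ and of the parameters $\nu,\vartheta,\eta,h,s,r$ below. We write $X\lessapprox Y$ if $X\le C(\ln(4/\eta))^CY$. The mean over $\T^d$ is denoted by $\langle\cdot\rangle$, and $\Pi_\nu=I-\nu\otimes\nu$. We work in two settings.

\emph{Curved setting.} Put $\lambda=1/\e$ and $y=\lambda x$. Let $t=\rho(y)$ be the signed distance to $\lambda\Gamma$, positive outside $\lambda D$. For $\vartheta\in\T^d$ the grains are the sets $z+T$ with $z\in\Z^d-\vartheta$ and $\rho(z)<0$. Problem \eqref{P} corresponds to $\vartheta=0$. Near $\lambda\Gamma$ we write $y=\lambda x+tn(x)$ with $x=x(y)\in\Gamma$, and we use $x(y)$ to extend functions defined on $\Gamma$. Then $\nabla\rho=n$ and $|\nabla^jn|\lesssim\e^j$. Integrals over $\lambda\Omega$ are taken with respect to $\e^{d-1}dy=\lambda\,dx$. Near $\lambda\Gamma$ this measure equals $(1+O(\e|t|))\,dt\,d\sigma(x)$.

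\emph{Flat setting.} For a unit vector $\nu$ we use the cylinder $\T^d\times\R$ with variables $(\theta,t)$. The gradient is $\DD_\nu=\nabla_\theta+\nu\partial_t$, and the grains form the set
$$
O_\nu=\{(\theta,t):\ \theta\in T,\ t<\nu\cdot\theta\}.
$$
Its translate by $s$ in $t$ is denoted by $O_\nu+s$. On each leaf $y\mapsto(y+\vartheta,\nu\cdot y)$ we see the usual gradient on $\R^d$, and the grains centered in $\{\nu\cdot z<0\}$. Local estimates on leaves, averaged over $\vartheta$, give estimates on the cylinder. In this setting $\nabla$ and $\dv$ refer to $\DD_\nu$.

Fix smooth positive functions $\omega_\pm(t)$, equal to $|t|$ for $\pm t\ge2$ and to $1$ for $\pm t\le0$. Put $\omega=\omega_+\omega_-$. For triples consisting of a matrix, a vector and a scalar, let
$$
[Z]=|Z_1|+\frac{|Z_2|}{\omega_+}+\frac{|Z_3|}{\omega_-},\qquad [F]_*=|F_1|+\omega_+|F_2|+\omega_-|F_3| .
$$
The $L^2$ norms of these quantities are $\|Z\|$ and $\|F\|_*$. The plain $L^2$ norm is $\|\cdot\|_2$, and $\langle F,Z\rangle=\int F\cdot Z$.

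For a pair $\w=(w,p)$ put $J\w=(\nabla w,w,p)$. We call $\w$ \emph{admissible} if $\|J\w\|<\infty$ and $w=0$ on the grains. In the curved setting we also require that $w=0$ on $\lambda\partial\Omega$ and that $p$ be normalized. In the flat setting we require $\omega_-\dv w\in L^2$. A \emph{solution with data} $F$ is an admissible $\w$ such that
$$
\cB(\w,\w'):=\int\nabla w:\nabla w'-p\dv w'-p'\dv w=\langle F,J\w'\rangle\quad\text{for all admissible }\w' .
$$
The component $F_3$ will always vanish on the grains. The values of a pressure on the grains are then immaterial, and for solutions we set them to zero.

For $Z=(S,w,p)$ define
$$
\cL Z=\big(\nabla w-S,\ \dv(pI-S),\ -\dv w\big),\qquad \cL'(\xi)Z=\big(w\otimes\xi,\ p\xi-S\xi,\ -w\cdot\xi\big).
$$
Integration by parts gives $\cB(\w,\w')=\langle\cL Z,J\w'\rangle$ for any choice of $S$. The second component of $\cL Z$ enters only off the grains. Also
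\begin{equation}\label{comm}
\cL(\varphi Z)=\varphi\cL Z+\cL'(\nabla\varphi)Z,\qquad [\cL'(\xi)Z]_*\lesssim|\xi|\,\omega[Z].
\end{equation}

We use Ne\v cas' inequality: on a bounded Lipschitz domain, $\inf_c\|p-c\|_2\lesssim\|\nabla p\|_{H^{-1}}$. On a half-space we use its equivalent form, that the divergence has a bounded right inverse from $L^2$ to $\dot H^1_0$ commuting with tangential translations. For these facts and for the regularity theory of the Stokes system see \cite{Ga}.

Let $\mathbf 1$ be the indicator of the complement of the full periodic array. Fix $0\le\psi\in C_0^\infty(\R^d)$, positive on $B(0,\sqrt d)$, and put $\bar p=\psi*(p\mathbf 1)/\psi*\mathbf 1$. Only finitely many patterns of grains occur in a block of cells of fixed size. So for a cell $Y$ and a fixed larger block $Y^*$, Ne\v cas' inequality gives
\begin{equation}\label{local}
\|p-\bar p\|_{L^2(Y\setminus\text{grains})}+\|\nabla\bar p\|_{L^2(Y)}\lesssim\|\nabla p\|_{H^{-1}(Y^*\setminus\text{grains})} .
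\end{equation}

\begin{lem}\label{L-solve}
In both settings there is a unique solution with data $F$, and $\|J\w\|\lesssim\|F\|_*$.
\end{lem}
\begin{proof}
Every point with $t\le C$ is within bounded distance of a grain. The Poincar\'e and Hardy inequalities therefore give $\|w/\omega_+\|_2\lesssim\|\nabla w\|_2$ for admissible velocities. Let $\mathcal N(p)$ be the supremum of $\int p\dv w$ over admissible velocities of bounded support with $\|\nabla w\|_2\le1$. We claim that for admissible pressures
\begin{equation}\label{infsup}
\|p/\omega_-\|_{L^2(\text{off the grains})}\lesssim\mathcal N(p).
\end{equation}
Test fields with disjoint supports can be added. Hence the squares of the right sides of \eqref{local}, over the cells meeting $\{t\le C\}$, sum to at most $C\mathcal N(p)^2$. In the region $\{t>\sqrt d\}$ there are no grains, and Ne\v cas' inequality gives $\|p\|_{L^2(t>\sqrt d)}\lesssim\mathcal N(p)$. By scaling, the constant does not depend on $\lambda$. Hardy's inequality for $\bar p$ on $\{t\le C\}$ now gives \eqref{infsup}.

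By duality, every $g$ that vanishes on the grains is the divergence of an admissible velocity with $\|\nabla w\|_2\lesssim\|\omega_-g\|_2$. In the curved setting this holds modulo a multiple of $\varphi_0$. To solve the problem, subtract a field with divergence $-F_3$, minimize over solenoidal fields, and recover the pressure from this right inverse.
\end{proof}

The next lemma is a weak form of Darcy's law. Put
$$
\Lambda_{ij}(\w)=pW_{ij}-\partial_iw\cdot W_j+\partial_iW_j\cdot w-\pi_jw_i .
$$
The coefficients of this expression are bounded.

\begin{lem}\label{L-darcy}
Fix a smooth $\kappa(t)$, equal to $1$ near $-\infty$ and to $0$ for $t\ge-\sqrt d$. Suppose that on a neighborhood of $\operatorname{supp}\kappa$ the pair $\w$ solves the Stokes system with force $\mathsf f$ off the grains, and $w=0$ on them. Put $A=\|J\w\|+\|\mathsf f\|_{L^2(t<0)}$. Then
\begin{equation}\label{D1}
\int\Lambda(\w):\nabla^2Q=-\int\mathsf f\cdot W\nabla Q
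\end{equation}
for $Q\in H^2$ with compact support in $\operatorname{supp}\kappa$, and
\begin{equation}\label{D2}
\int\kappa\bar p\,K:\nabla^2q=-\int\Lambda(\w):\big(\nabla^2(\kappa q)-\kappa\nabla^2q\big)-\int\mathsf f\cdot W\nabla(\kappa q)+O(A\|\nabla^2q\|_2).
\end{equation}
Here $q\in H^2(\lambda D)$ in the curved setting. In the flat setting $\mathsf f=0$, $q$ is bounded, and $\nabla q,\nabla^2q$ decay exponentially as $t\to-\infty$.
\end{lem}
\begin{proof}
Test the equation for $\w$ with $W_j\partial_jQ$, and the cell problems with $w\,\partial_jQ$. Subtracting, and using $\int w\cdot\nabla Q=0$, we get \eqref{D1}. In the flat setting a cutoff argument extends it to $Q=\kappa q$.

By \eqref{local} and the equation, $\Lambda-\bar pW$ and $\nabla\bar p$ have $L^2$ norm $O(A)$ on $\operatorname{supp}\kappa$. The fields $W_j-Ke_j$ are Lipschitz and solenoidal with mean zero. So $W_{ij}-K_{ij}=\partial_k\Theta_{kij}$, with $\Theta$ bounded, periodic and skew in $k,i$. Therefore
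$$
\int\kappa\bar p\,(W-K):\nabla^2q=-\int\Theta_{kij}\,\partial_k(\kappa\bar p)\,\partial_i\partial_jq=O(A\|\nabla^2q\|_2).
$$
Now \eqref{D2} follows from \eqref{D1} with $Q=\kappa q$.
\end{proof}

Finally we count the frequencies that are nearly parallel to $\nu$. For $0<\eta\le1\le\ell$ put
$$
N_{\eta,\ell}(\nu)=\sum_{k\in\Z^d\setminus\{0\}}\big(1+\eta|k|+\ell|\Pi_\nu k|\big)^{-d-1}.
$$

\begin{lem}\label{L-count}
One has $\eta N_{\eta,\ell}\lesssim1$ and $\eta\int_{S^{d-1}}N_{\eta,\ell}\lesssim\ell^{1-d}$. For a spherical cap $\mathcal C$ of radius $r$,
$$
\eta\int_{\mathcal C}N_{\eta,\ell}\lessapprox\ell^{1-d}r^{d-1}+\eta\ell^{-1}r^{d-2}.
$$
\end{lem}
\begin{proof}
We have $N_{\eta,\ell}\lesssim\sum_{j\ge0}2^{-j(d+1)}N^j$, where $N^j(\nu)$ counts the $k\ne0$ with $|k|\le2^j/\eta$ and $|\Pi_\nu k|\le2^j/\ell$. Clearly $N^j\lesssim2^{jd}/\eta$, which gives the first bound.

Let $H\le 2^j/\eta$ be dyadic. A vector with $H\le|k|<2H$ is counted only when $\nu$ lies in two caps of radius $Cv$, where $v=2^j/(\ell H)$. Summing $H^dv^{d-1}$ over $H$ gives $\int N^j\lesssim2^{jd}\ell^{1-d}/\eta$, and hence the second bound.

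These two caps meet $\mathcal C$ only if $\pm k$ lies in a cone of aperture $C(r+v)$. There are $O(H(1+H(r+v))^{d-1})$ such $k$, and each contributes $O(\min(r,v)^{d-1})$ to $\int_{\mathcal C}N^j$. Their total contribution is
$$
O\big(Hvr^{d-2}+H(Hvr)^{d-1}\big)=O\big(2^j\ell^{-1}r^{d-2}+2^{j(d-1)}H\ell^{1-d}r^{d-1}\big).
$$
It remains to sum over $H$ and $j$.
\end{proof}

\section{The flat interface}\label{sec-flat}

By \emph{layer data} we mean a triple $F(\nu,\theta,t)$ that is bounded together with all its derivatives in $(\nu,t)$, is supported in a fixed set $|t|\le t_*$, and satisfies $F_3=0$ for $\theta\in T$. We may assume $t_*\ge\sqrt d$. Let $\w_\nu=(w,p)$ be the flat solution with data $F(\nu)$. Put $S=\DD_\nu w-F_1$ and $Z_\nu=(S,w,p)$, so that $\cL_\nu Z_\nu=F(\nu)$. Translates are written $Z^s(\theta,t)=Z(\theta,t-s)$.

\begin{lem}\label{L-shift}(Shift and decay) For $Z=Z_\nu$, $h\ge1$ and $0<|s|\le2$,
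$$
\|Z\|^2_{\{|t|\ge h-1\}}\lesssim h^{-1},\qquad\|Z^s-Z\|^2_{\{|t|\ge h-1\}}\lesssim h^{-1}|s|\ln^2(4/|s|).
$$
\end{lem}
\begin{proof}
We start with $h=1$. The first bound is Lemma \ref{L-solve}. For the second we may assume $s>0$. The field $w$ minimizes
$$
\mathcal J(v)=\tfrac12\|\nabla v\|_2^2-\int F_1:\nabla v-\int F_2\cdot v
$$
among fields with $v=0$ on $O_\nu$ and $\dv v=-F_3$. For every such field, $\mathcal J(v)-\mathcal J(w)=\frac12\|\nabla(v-w)\|_2^2$. The translate $w^s$ vanishes on $O_\nu+s\supset O_\nu$. Correct its divergence by a field of norm $O(s)$ to obtain a competitor $v$. Since the data are Lipschitz in $t$, we have $\mathcal J(v)=\mathcal J(w)+O(s)$. Hence $\|\nabla(w^s-w)\|_2^2\lesssim s$.

Applying \eqref{infsup} with the grains $O_\nu+s$, we see that $(p^s-p)/\omega_-$ has norm $O(s^{1/2})$ off $O_\nu+s$. On $O_\nu+s$ we have $p^s=0$. It remains to bound $\mu(s)=s^{-1/2}\|p\|_{L^2(O_\nu+s)}$. By the estimate just proved, the norm of $p$ on $(O_\nu+2s)\setminus(O_\nu+s)$ is at least $s^{1/2}(\mu(s)-C)$. Hence $\mu(2s)\ge\mu(s)-C$, and so $\mu(s)\lesssim\ln(4/s)$.

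Both $\w_\nu$ and $\w_\nu^s-\w_\nu$ solve the homogeneous system for $|t|>t_1:=t_*+2$. Let $\w=(w,p)$ now be any such pair, and let $A=\|J\w\|$. It suffices to show that $\|J\w\|^2_{\{h\le|t|\le2h\}}\lesssim A^2/h$ for large $h$.

For $t>t_1$ we expand in the functions $e^{2\pi ik\cdot(\theta-t\nu)}$. Each coefficient is a Stokes solution in a half-space with tangential frequency $\xi=2\pi\Pi_\nu k$. Its velocity has the form $(\alpha+\alpha'|\xi|(t-t_1))e^{-|\xi|(t-t_1)}$, where $|\alpha'|\lesssim|\alpha|$. Thus for $t\ge2t_1$
$$
\|w(t)\|_{L^2(\T^d)}+t\|\nabla w(t)\|_{L^2(\T^d)}+t\|p(t)\|_{L^2(\T^d)}\lesssim\|w(t_1)\|_{L^2(\T^d)}\lesssim A .
$$

For the porous side put $U_h=\{-4h<t<-h/2\}$. Let $g$ be a trigonometric polynomial in $\theta$ supported in $U_h$. Let $q$ be the bounded solution of $K:\nabla^2q=g$ in $t<0$ with $q=0$ at $t=0$. Solving mode by mode gives
$$
\|\nabla^2q\|_2\lesssim\|g\|_2,\qquad\sup_t\|\nabla q(t)\|_{L^2(\T^d)}\lesssim h^{1/2}\|g\|_2 .
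$$
By \eqref{D2}, $|\int\bar pg|\lesssim Ah^{1/2}\|g\|_2$. With \eqref{local} this yields $\|p\|_{L^2(U_h)}\lesssim Ah^{1/2}$. Now test the equation with $\phi^2w$, where $\phi(t)$ is a cutoff adapted to $U_h$. Since $\|\phi w\|_2\lesssim\|\nabla(\phi w)\|_2$, we obtain
$$
\|\phi w\|_2+\|\nabla(\phi w)\|_2\lesssim h^{-1}\big(\|w\|_{L^2(U_h)}+\|p\|_{L^2(U_h)}\big)\lesssim Ah^{-1/2}.\qedhere
$$
\end{proof}

Let $\eta\le1$ be dyadic. A scalar family $G(\nu,\theta,t)$ is \emph{small at level} $\eta$ if it is supported in $|t|\le C/\eta$ and
$$
\sup_\nu\|(\eta\nabla_\nu)^i(\eta\partial_t)^jG(\nu)\|_2\lessapprox\eta^{1/2}\quad\text{for all }i,j\ge0 .
$$
Here $\nabla_\nu$ is the gradient on the sphere, and the constants may depend on $i,j$. For triples we use the norm $\|\cdot\|$, or $\|\cdot\|_*$ if the triple is a residual.

\begin{lem}\label{L-prof}(Smooth profiles) There are families $Z^\eta=(S^\eta,w^\eta,p^\eta)$ and residuals $E^\eta$ with the following properties.
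\begin{itemize}
\item[(a)] $w^\eta(\nu)=0$ on $O_\nu+\eta/2$, and $\cL_\nu Z^\eta=F+E^\eta$. The second component of this equation is asserted only off $O_\nu-\eta/2$.
\item[(b)] $\|Z^\eta(\nu)-Z_\nu\|\lessapprox\eta^{1/2}$.
\item[(c)] The families $E^\eta$, $\eta\omega Z^\eta$, $\eta\nabla_\nu Z^\eta$, $Z^\eta-Z^{2\eta}$ and $\DD_\nu(w^\eta-w^{2\eta})$ are small at level $\eta$. For $\eta=2$ we put $Z^\eta=0$ and $E^\eta=-F$.
\end{itemize}
Moreover, $\nu\mapsto Z_\nu$ is H\"older continuous in the norm $\|\cdot\|$.
\end{lem}
\begin{proof}
In this proof superscripts $s$ denote translates. First fix a direction $\nu_0$ and let $Z=Z_{\nu_0}$. Take $\phi\in C_0^\infty(1,2)$ with integral one. Put $Z_s=\int Z^{s\sigma}\phi(\sigma)\,d\sigma$ and, for $s>0$,
$$
Z_{[s]}=(S_{-s},w_s,p_{-s}).
$$
Thus the velocity comes from media with more grains, and the stress from media with fewer grains. In particular $w_s=0$ on $O_{\nu_0}+s$, while the second equation holds, with averaged data, off $O_{\nu_0}-s$.

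Let $\zeta_1=\zeta\in C_0^\infty(-4t_1,4t_1)$ equal one on $[-2t_1,2t_1]$. For dyadic $h\ge2$ put $\zeta_h(t)=\zeta(t/h)-\zeta(2t/h)$. Define
$$
\tilde Z=\sum_{1\le h\le1/\eta}\zeta_hZ_{[\eta h]} .
$$
Let $s=\eta h$. The components of $Z_{[s]}-Z$, of $S_s-S_{-s}$, and of $(s\partial_t)^jZ_{[s]}$ for $j\ge1$ are averages of differences $Z^{\pm s\sigma}-Z$. By Lemma \ref{L-shift} their squared norms on $\operatorname{supp}\zeta_h$ are $\lessapprox s/h=\eta$. On this set $\omega\approx h$ (for $h=1$, $\omega\approx1$), $|\zeta_h^{(j)}|\lesssim h^{-j}$, and $\|Z_{[s]}\|^2\lesssim1/h$. There are $O(\ln(4/\eta))$ values of $h$, and $\sum\zeta_h=\zeta(\eta t)$. It follows that
\begin{equation}\label{tildeZ}
\|\tilde Z-Z\|+\|\eta\omega\tilde Z\|+\|\omega(\eta\partial_t)^j\tilde Z\|\lessapprox\eta^{1/2}\qquad(j\ge1).
\end{equation}
By \eqref{comm} we have $\cL_{\nu_0}\tilde Z=F(\nu_0)+\tilde E$, with the second component taken off $O_{\nu_0}-\eta$, where
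$$
\tilde E=\sum_h\zeta_h\,(S_{\eta h}-S_{-\eta h},0,0)+\sum_h\zeta_h'\,\cL'(\nu_0)Z_{[\eta h]}+O(\eta).
$$
The last term comes from averaging $F$. It is supported in $|t|\le t_1$, and all its $t$-derivatives are $O(\eta)$. Write
$$
\sum_h\zeta_h'Z_{[\eta h]}=\sum_h\zeta_h'(Z_{[\eta h]}-Z)+\eta\zeta'(\eta t)Z .
$$
The bounds above, \eqref{comm} and Lemma \ref{L-shift} then give $\|\tilde E\|_*\lessapprox\eta^{1/2}$. Differentiating the formula for $\tilde E$ term by term gives the same bound for $(\eta\partial_t)^j\tilde E$.

Next let $|\nu-\nu_0|\le\eta/\sqrt d$. Then $O_\nu+\eta/2\subset O_{\nu_0}+\eta$ and $O_{\nu_0}-\eta\subset O_\nu-\eta/2$. The residual of $\tilde Z$ for the direction $\nu$ is
\begin{equation}\label{resnu}
\tilde E+\cL'(\nu-\nu_0)\partial_t\tilde Z+F(\nu_0)-F(\nu).
\end{equation}
It is small by \eqref{comm} and \eqref{tildeZ}. Lemma \ref{L-solve} now gives
\begin{equation}\label{close}
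\|\tilde Z-Z_\nu\|\lessapprox\eta^{1/2},
\end{equation}
except for the pressure on $O_\nu$. There $p_\nu=0$. Also $O_\nu\subset O_{\nu_0}+\eta$, where the pressure of $\tilde Z$ is controlled by \eqref{tildeZ} and the bound for $\mu(\eta)$ in the proof of Lemma \ref{L-shift}. So \eqref{close} holds in full. Together with \eqref{tildeZ} it proves the H\"older continuity.

Finally take a partition of unity $\varphi_j$ on the sphere, subordinate to boundedly overlapping caps of radius $\eta/\sqrt d$ with centers $\nu_j$. Put $Z^\eta(\nu)=\sum\varphi_j(\nu)\tilde Z_j$, where $\tilde Z_j$ is built from $\nu_j$. Combine the residuals \eqref{resnu} in the same way to get $E^\eta$. Then (a) and (b) hold, and $E^\eta$ is small.

For the next three families in (c), derivatives that involve $t$ are bounded by \eqref{tildeZ}. Derivatives in $\nu$ alone are bounded by \eqref{tildeZ} and \eqref{close}, because $\sum\nabla_\nu^i\varphi_j=0$ for $i\ge1$. The last family is covered by the identity $\DD_\nu w^\eta=S^\eta+F_1+E_1^\eta$.
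\end{proof}

We can now define the coefficients. Let $\chi(t)$ be smooth, equal to $0$ for $t\le\sqrt d$ and to $1$ for $t\ge\sqrt d+1$. For $\tau\in\R^d$ and $\alpha\in\R$ consider the layer data
\begin{equation}\label{Fdef}
F[\tau,\alpha]=-\chi'(t)\,\big(t\,\Pi_\nu\tau\otimes\nu,\ \alpha\nu-\Pi_\nu\tau,\ 0\big).
\end{equation}
Let $\tau\perp\nu$, and let $\w_\nu=(w,p)$ be the solution with these data. By \eqref{comm}, the pair $(V,P)=\chi\cdot(t\tau,\alpha)+\w_\nu$ solves the homogeneous Stokes system off $O_\nu$. It is the shear flow over the flat porous bed. For $\tau=0$ it equals $(0,\alpha)$.

The flux $\langle w\cdot\nu\rangle$ is constant in $t$ and square integrable near $-\infty$, so it is zero. Averaging the equations over $\theta$ shows that $\langle w\rangle$ is constant for $t>\sqrt d+1$. By \eqref{D1} with $Q=Q(t)$, the function $\langle\nu\cdot\Lambda(\w_\nu)\nu\rangle$ is affine for $t<-\sqrt d$. It is constant there because $\|J\w_\nu\|<\infty$. We define $M$ and $m$ by
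\begin{equation}\label{Mm}
\langle w\rangle=M(\nu)\tau\quad(t>\sqrt d+1),\qquad\langle\nu\cdot\Lambda(\w_\nu)\nu\rangle=(\nu\cdot K\nu)\big(\alpha+m(\nu)\cdot\tau\big)\quad(t<-\sqrt d).
\end{equation}
They are H\"older continuous by Lemma \ref{L-prof}.

For $\alpha=0$ and $t_0\ge\sqrt d+1$, the field $V-(t-t_0)_+\tau$ has finite energy and is driven by the force $\tau$ concentrated on $t=t_0$. The Dirichlet form of two such fields is therefore $\tau'\cdot(M+t_0I)\tau$. So $M$ is symmetric. The slip length $M+t_0I$, measured from a plane above the grains, is positive definite.

\section{Proof of the convergence result}

In the curved setting, for a family $G$ put
$$
G^\flat(y)=G(n(y),y+\vartheta,\rho(y)).
$$
Our families are smooth in $(\nu,t)$ with values in $L^2(\T^d)$. By Sobolev embedding in $(\nu,t)$, the function $G^\flat$ is in $L^2$ for every $\vartheta$. Also
\begin{equation}\label{chain}
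\nabla G^\flat=(\DD_\nu G)^\flat+(\nabla_\nu G)^\flat\,\nabla n .
\end{equation}

\begin{prop}\label{Prop}
Assume (i)--(iii). Let $F,F'$ be layer data and put $\cI(\nu)=\langle F'(\nu),J\w_\nu\rangle$, where $\w_\nu$ has data $F(\nu)$. Let $a\in C^\infty(\Gamma)$, and let $\w$ be the solution with data $aF^\flat$. Then for all $b\in H^{1/2}(\Gamma)$
$$
\Big|\langle bF'^\flat,J\w\rangle-\int_\Gamma ab\,\cI(n)\,d\sigma\Big|\le C\delta|\ln\e|^C\|b\|_{H^{1/2}(\Gamma)} .
$$
\end{prop}

\noindent\textbf{Proof of Theorem \ref{T1}.} The proof has seven steps. Steps 1--5 prove the proposition.

\step{Step 1. Reduction to weights of one scale.} Let $\|b\|_{H^{1/2}}\le1$. By Lemma \ref{L-solve},
\begin{equation}\label{triv}
|\langle bF'^\flat,J\w\rangle|+\Big|\int_\Gamma ab\,\cI(n)\,d\sigma\Big|\lesssim\|b\|_{L^2(\Gamma)} .
\end{equation}
Extend $b$ to $H^1(\R^d)$ and take its Littlewood--Paley decomposition. The frequencies above $1/\e$ have a trace of $L^2$ norm $O(\e^{1/2})$, and \eqref{triv} disposes of them. There remain $O(|\ln\e|)$ pieces. Each has frequencies $O(1/r)$ and $L^2(\R^d)$ norm $O(r)$, for some $r\in[\e,1]$. We fix one piece, call its trace $b$, and put $L=r/\e$.

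A smooth function $c$ near $\lambda\Gamma$ is a \emph{weight of scale $r$ with majorant} $\beta$ if $L^j|\nabla^jc(y)|\lesssim\beta(x(y))$ for $j\le d+1$. By Bernstein's inequality, $b$ and $L\nabla b$ are such weights. Their majorant may be chosen so that, for a boundedly overlapping cover of $\Gamma$ by patches $\Gamma_i$ of diameter about $r$,
\begin{equation}\label{beta}
\sum_i\sup_{\Gamma_i}\beta^2\lesssim r^{2-d},\qquad\text{and hence}\quad\int_\Gamma\beta^2\,d\sigma\lesssim r .
\end{equation}
The functions $a$, $\lambda\nabla a$ and $\lambda\nabla n$ are weights of scale $1$ with majorant $1$.

Let $\eta_0$ be the least dyadic number that is at least $\max(\delta,1/L)$. We use only levels $\eta\ge\eta_0$, so that
\begin{equation}\label{range}
\e\le\eta^2,\qquad L\eta\ge1 .
\end{equation}

\step{Step 2. Trial functions.} Put $\tilde\w_\eta=a\,(w^\eta,p^\eta)^\flat$. If $y=z+\theta$, with $z$ a lattice point and $\theta\in T$, then $\rho(y)=\rho(z)+n(y)\cdot\theta+O(\e)$. By Lemma \ref{L-prof}(a), the velocity of $\tilde\w_\eta$ vanishes on every grain that is present. The equation for $Z^\eta$ is valid on the place of every absent grain. So by \eqref{comm} and \eqref{chain}, $\tilde\w_\eta$ solves the problem with data $aF^\flat+\cE_\eta$, where
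\begin{equation}\label{res}
\cE_\eta=a(E^\eta)^\flat+\cL'(\nabla a)(Z^\eta)^\flat+a\sum_k\cL'(\nabla n_k)(\partial_{\nu_k}Z^\eta)^\flat .
\end{equation}
Define $\w'$, $\tilde\w'_\eta$ and $\cE'_\eta$ in the same way from $b$ and $F'$.

By \eqref{range}, on $|t|\le C/\eta$ we have $\omega/L\le\eta\omega$ and $\e\omega/\eta\lesssim1$. Combining these with \eqref{comm} and Lemma \ref{L-prof}(c), we obtain the following structure. After multiplication by the factors $\omega_\pm^{\pm1}$ in their norms, all components of
$$
\cE'_\eta\qquad\text{and}\qquad J(\tilde\w'_\eta-\tilde\w'_{2\eta})
$$
are finite sums of terms $cG^\flat$. Here $G$ is small at level $\eta$, and $c$ is a weight of scale $r$ with majorant $\beta$. The same holds for the unprimed quantities, with scale $1$ and majorant $1$.

Let $I=\langle bF'^\flat,J\w\rangle=\cB(\w,\w')$ and
$$
I_\eta=\langle bF'^\flat,J\tilde\w_\eta\rangle+\langle aF^\flat,J\tilde\w'_\eta\rangle-\cB(\tilde\w_\eta,\tilde\w'_\eta).
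$$
These are functions of $\vartheta$, and $I_2=0$. The symmetry of $\cB$ and Lemma \ref{L-solve} give
\begin{gather}
|I-I_\eta|=|\cB(\w-\tilde\w_\eta,\w'-\tilde\w'_\eta)|\lesssim\|\cE_\eta\|_*\|\cE'_\eta\|_*,\label{gal}\\
I_\eta-I_{2\eta}=-\langle\cE'_\eta,J(\tilde\w_\eta-\tilde\w_{2\eta})\rangle-\langle\cE_{2\eta},J(\tilde\w'_\eta-\tilde\w'_{2\eta})\rangle.\label{tele}
\end{gather}

\step{Step 3. Reduction to oscillatory integrals.} Let $G,G'$ be small at level $\eta$, and let $c$ be a weight of scale $r$ with majorant $\beta$. Put
$$
R=(\eta/\e)^{1/2},\qquad\ell=\min(L,R),\qquad N(x)=N_{\eta,\ell}(n(x)).
$$
We claim that for every $\vartheta$
\begin{equation}\label{quad}
\Big|\int cG^\flat G'^\flat-\int_{\T^d}\Big(\int cG^\flat G'^\flat\Big)d\vartheta\Big|\lessapprox\eta\int_\Gamma\beta N\,d\sigma .
\end{equation}
Let $H(y,\theta)=c(y)\,(GG')(n(y),\theta,\rho(y))$. As a function of $\vartheta$, the first integral has Fourier coefficients
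$$
\e^{d-1}\int_{\T^d}\int_{\R^d}H(y,\theta)\,e^{2\pi ik\cdot(y-\theta)}\,dy\,d\theta .
$$
Split $H$ by a partition of unity in $y$, adapted to balls of radius $\ell$. Let $\nu$ be the normal at the center of one ball. For $k\ne0$ choose $v$ with
$$
|v|\le\ell,\qquad|v\cdot\nu|\le\eta,\qquad k\cdot v\gtrsim\eta|k|+\ell|\Pi_\nu k| .
$$
Since $\e\ell^2\le\eta$, on this ball $(v\cdot\nabla)^j\rho$ and $(v\cdot\nabla)^jn$ are $O(\eta)$ for all $j\ge1$. So $v\cdot\nabla$ acts on $G$ and $G'$ like a combination of $\eta\partial_t$ and $\eta\nabla_\nu$. It acts boundedly on $c$ and on the partition of unity.

Integrating by parts $d+1$ times along $v$, we gain the factor $(1+\eta|k|+\ell|\Pi_\nu k|)^{-d-1}$. This factor changes by a bounded multiple when $\nu$ is replaced by $n(y)$, for $y$ in the ball. Sum over the balls and over $k\ne0$. Then integrate along each normal line, applying the Cauchy--Schwarz inequality in $(\theta,t)$. This proves \eqref{quad}.

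Taking $G'=G$, and $c^2$ in place of $c$, we also get
\begin{equation}\label{samp}
\|cG^\flat\|_2^2\lessapprox\eta\int_\Gamma\beta^2(1+N)\,d\sigma .
\end{equation}

\step{Step 4. Decay of the oscillating part.} This is the only step that uses (iii). The Gauss map is bi-Lipschitz, so Lemma \ref{L-count} gives $\eta\int_\Gamma N\lesssim\ell^{1-d}$. By the choice of $\delta$,
$$
R^{1-d}\le(\delta/\e)^{(1-d)/2}\le\delta\le\eta .
$$
Put $X=\eta\int_\Gamma\beta^2N$. If $L\le R$, then $X\lesssim r=\e\ell$, by \eqref{beta} and the first bound of Lemma \ref{L-count}. If $L>R$, apply the last bound of that lemma on each patch $\Gamma_i$. Since $\eta/R=\e R$, this gives $X\lessapprox rR^{1-d}+\e\ell$. In both cases the Cauchy--Schwarz inequality yields
$$
\eta\int_\Gamma\beta N\lesssim(\ell^{1-d}X)^{1/2}\lessapprox R^{1-d}+\e^{1/2}\lesssim\delta .
$$
By \eqref{tele} and \eqref{quad}, each difference $I_\eta-I_{2\eta}$ deviates from its mean over $\vartheta$ by $\lessapprox\delta$. Summing over the levels, we find that $I_{\eta_0}$ deviates from its mean by at most $C\delta|\ln\e|^C$.

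Next, \eqref{samp} gives $\|\cE_\eta\|_*^2\lessapprox\eta$ and $\|\cE'_\eta\|_*^2\lessapprox\eta r+\e\ell$. Take $\eta=\eta_0$. If $\eta_0\approx\delta$, then $\e\ell\le\e R\lesssim\delta$. If $\eta_0\approx1/L$, then $\eta_0(\eta_0r+\e\ell)\lesssim\e$. In both cases \eqref{gal} gives $|I-I_{\eta_0}|\lessapprox\delta$.

\step{Step 5. The mean value.} We show that
\begin{equation}\label{mean}
\Big|\int_{\T^d}I_\eta\,d\vartheta-\int_\Gamma ab\,\cI(n)\,d\sigma\Big|\lessapprox\eta\int_\Gamma\beta\,d\sigma .
\end{equation}
Write $I_\eta=\langle bF'^\flat,J\tilde\w_\eta\rangle-\langle\cE_\eta,J\tilde\w'_\eta\rangle$. Averaging over $\vartheta$ turns $y+\vartheta$ into an independent variable $\theta$. So we may work on each normal line separately. Let $\w^\eta=(w^\eta,p^\eta)$. The leading part is $a(x)b(x)$ times
$$
\langle F',J\w^\eta\rangle-\langle E^\eta,J\w'^\eta\rangle,\qquad\text{evaluated at }\nu=n(x).
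$$
By \eqref{gal} in the flat setting, this differs from $\cI(n(x))$ by $\lessapprox\eta$. The remaining terms, divided by $\beta(x)$, are of four kinds.
\begin{itemize}
\item The Jacobian contributes $\lessapprox\e/\eta$.
\item The terms of $J\tilde\w_\eta$ with $\nabla a$ or $\nabla n$ are paired with $F'$. They contribute $\lessapprox\e\eta^{-1/2}$.
\item The terms of $J\tilde\w'_\eta$ with $\nabla b$ or $\nabla n$ are small, and they are paired with the small residual $\cE_\eta$. They contribute $\lessapprox\eta$.
\item The last two terms of \eqref{res} are paired with $J\w'^\eta$. By \eqref{comm} they contribute at most $C\e\,(\|Z^\eta\|+\|\nabla_\nu Z^\eta\|)\,\|\omega J\w'^\eta\|\lessapprox\e/\eta$.
\end{itemize}
Since $\e/\eta\le\eta$, this proves \eqref{mean}. For $\eta=\eta_0$ its right side is $\lesssim\eta_0r^{1/2}\lesssim\delta$. Together with Step 4, this proves Proposition \ref{Prop}.

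\step{Step 6. The slip law.} Now $\vartheta=0$. We rescale a velocity $u$ to $\lambda u(\e y)$ and a pressure $p$ to $p(\e y)$, so that the force becomes $\e f$. Let
$$
\w=(w,p)=\big(\lambda(u_\e-\chi u_0),\ p_\e-\chi p_0\big),\qquad\chi=\chi(\rho).
$$
Let $Z_0$ be the rescaled triple $(\nabla u_0,u_0,p_0)$. By \eqref{comm}, $\w$ has data
$$
-\chi'\cL'(n)Z_0+(0,(1-\chi)\e f,0).
$$
On $\operatorname{supp}\chi'$ we have $Z_0=(\tau\otimes n,t\tau,p_0|_\Gamma)+O(\e)$. Hence the data differ from $F[\tau,p_0]^\flat$ by $O(\e^{1/2})$ in the norm $\|\cdot\|_*$. In particular $\|J\w\|\lesssim1$. Since \eqref{Fdef} is linear in $(\tau,\alpha)$, Proposition \ref{Prop} applies to $\w$, with an extra error $O(\e^{1/2}\|b\|_{L^2})$.

Let $\|g\|_{L^2(\Omega_0)}\le1$. Let $(v,q)\in H^2\times H^1$ solve the Stokes system in $\Omega_0$ with force $g$ and zero boundary values. Put $\tau'=\partial_nv$. Then $\tau'$ and $q|_\Gamma$ are bounded in $H^{1/2}(\Gamma)$, and by the definition of $u_1$
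$$
\int_{\Omega_0}u_1\cdot g\,dx=\int_\Gamma\tau'\cdot M(n)\tau\,d\sigma .
$$
Let $Z'$ be the rescaled triple $(\nabla v,v,q)$, and put $\chi_1(t)=\chi(t-1)$. The data of $\w$ vanish where $\chi_1\ne0$. Testing with $\chi_1$ times the rescaled pair $(v,q)$ therefore gives
$$
\int\chi_1\,g\cdot w\,dx=-\langle\chi_1'\cL'(n)Z',J\w\rangle .
$$
The rescaled functions $\nabla^2v$ and $\nabla q$ have $L^2$ norm $O(\e^{1/2})$. Integrating along normals, we get $Z'=(\tau'\otimes n,t\tau',q|_\Gamma)+O(\e^{1/2})$ in $L^2(\operatorname{supp}\chi_1')$.

So we apply the proposition with $F'$ given by \eqref{Fdef}, with $\chi_1$ in place of $\chi$ and $(\tau',q)$ in place of $(\tau,\alpha)$. These data do not depend on $\theta$. By \eqref{Mm} the corresponding integrand on $\Gamma$ is
$$
-\int\chi_1'(t)\,(qn-\tau')\cdot M(n)\tau\,dt=\tau'\cdot M(n)\tau .
$$
By duality, $\|\chi_1w-u_1\|_{L^2(\Omega_0,dx)}\le C\delta|\ln\e|^C$. Finally, $\|(1-\chi_1)w\|_{L^2(\Omega,dx)}\lesssim\e^{1/2}\|J\w\|$ and $\|(1-\chi)u_0\|_{L^2(\Omega_0)}\lesssim\e^{3/2}$. This proves the velocity estimate.

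\step{Step 7. The pressure law.} Let $\|g\|_{L^2(D)}\le1$, and let $q\in H^2(D)\cap H^1_0(D)$ solve $K:\nabla^2q=g$. By the definition of $p_D$,
\begin{equation}\label{pD}
\int_Dp_Dg\,dx=\int_\Gamma(n\cdot Kn)(p_0+m(n)\cdot\tau)\,\partial_nq\,d\sigma-\int_Df\cdot K\nabla q\,dx .
\end{equation}
Apply \eqref{D2} to $\w$ and $\tilde q=\lambda q(\e y)$, with $\kappa(t)=\chi(-t)$ and $\mathsf f=\e f$. Here $A\lesssim1$ and $\|\nabla^2\tilde q\|_2\lesssim\e^{1/2}$. The left side of \eqref{D2} is $\int_D\kappa\bar pg\,dx$. The force term is
$$
-\int_Df\cdot W(x/\e)\nabla(\kappa q)\,dx=-\int_Df\cdot K\nabla q\,dx+O(\e^{1/2}).
$$
As in Step 6,
$$
\nabla^2(\kappa\tilde q)-\kappa\nabla^2\tilde q=(t\kappa)''\,\partial_nq\ n\otimes n+O(\e^{1/2})\quad\text{in }L^2 .
$$
Define $F'$ by $F'\cdot J\w=-(t\kappa)''\,\nu\cdot\Lambda(\w)\nu$. These are layer data, because $W=0$ on $T$. Apply the proposition with $b=\partial_nq$. Since $\int(t\kappa)''dt=-1$, formula \eqref{Mm} identifies the main term with the boundary integral in \eqref{pD}. Therefore
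$$
\|\kappa\bar p-p_D\|_{L^2(D)}\le C\delta|\ln\e|^C .
$$
By \eqref{local} and $\|J\w\|\lesssim1$, we have $\|p_\e-\kappa\bar p\|_{L^2(D\setminus T_\e)}\lesssim\e^{1/2}$. The proof of Theorem \ref{T1} is complete. $\square$

\section{Optimality: proof of Theorem \ref{T2}}

Like \cite[Section 3]{ASS}, we use the equidistribution of $\lambda\Gamma$ modulo one. Under (iii), for smooth $\psi$ and $k\in\Z^d\setminus\{0\}$, stationary phase gives $\int_\Gamma\psi(x)e^{2\pi i\lambda k\cdot x}d\sigma\to0$. Hence the pairs $(x,\lambda x\bmod\Z^d)$ equidistribute in $\Gamma\times\T^d$.

Choose $\varrho>0$ with $B(0,2\varrho)\subset T$. Let $x\in\Gamma$ and $0<t<\varrho/2$. Suppose that $\theta=\lambda x+tn(x)\bmod\Z^d$ satisfies $|\theta|<2\varrho$ and $n(x)\cdot\theta>\varrho$. The center of the corresponding grain then has $\rho=t-n\cdot\theta+O(\e)<0$. So this grain is present, and $u_\e(x+\e tn)=0$. The set of such $\theta$ has a volume $v_0>0$ that does not depend on $x$.

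The boundary values of $u_1$ are H\"older continuous, so $u_1$ is continuous on $\overline{\Omega_0}$. Thus
$$
(u_0+\e u_1)(x+\e tn)=\e\big(t\tau+M(n)\tau+o(1)\big)
$$
uniformly in $x$ and $t$. Integrating over the points described above, we obtain
$$
\liminf_{\e\to0}\e^{-3}\|u_\e-u_0-\e u_1\|^2_{L^2(\Omega)}\ge v_0\int_\Gamma\int_0^{\varrho/2}|t\tau+M\tau|^2\,dt\,d\sigma\ge\frac{v_0\varrho^3}{96}\int_\Gamma|\tau|^2\,d\sigma .
$$
This proves the theorem. $\square$

\section{Proof of Theorem \ref{T3}}

By Steps 6 and 7 it suffices to show that the difference in Proposition \ref{Prop} tends to zero, uniformly for $b$ in the unit ball of $H^{1/2}(\Gamma)$. This ball is compact in $L^2(\Gamma)$. By \eqref{triv} it is therefore enough to treat one smooth $b$, for which we take $r=1$ and $\beta=1$.

Fix a level $\eta$ and let $\e\to0$. Then \eqref{range} holds, and $\ell=R\to\infty$. If $\nu\notin\R\Z^d$, then $\Pi_\nu k\ne0$ for every $k\ne0$. By dominated convergence,
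$$
\int_\Gamma N_{\eta,\ell}(n)\,d\sigma\to0,
$$
and the same is true at each of the finitely many coarser levels.

Steps 2, 3 and 5 do not use convexity. By \eqref{tele} and \eqref{quad}, the deviation of $I_\eta$ from its mean tends to zero. Estimates \eqref{gal}, \eqref{samp} and \eqref{mean} then give
$$
\limsup_{\e\to0}\Big|I-\int_\Gamma ab\,\cI(n)\,d\sigma\Big|\le C\eta\,(\ln(4/\eta))^C .
$$
Letting $\eta\to0$ finishes the proof. $\square$

\end{document}
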